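\documentclass[11pt]{amsart}

\usepackage[colorlinks=true]{hyperref}
\usepackage[text={6.1in,8.5in},centering]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ph}{\varphi}
\newcommand{\epsi}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}
\title{Scalability without formality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
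  Berdnikov and Manin characterized the formal spaces which admit linear Lipschitz nullhomotopies. We remove the formality hypothesis. A simply connected finite complex admits linear nullhomotopies if and only if its real cohomology embeds in a product of exterior algebras and its homotopy groups have the same ranks as those of the formal space with the same cohomology ring. Some non-formal spaces qualify. For every simply connected finite complex, we determine the size of nullhomotopies and the distortion of homotopy groups, up to a constant factor if the cohomology embeds and up to logarithmic factors otherwise. We also show that a simply connected closed $n$-manifold is elliptic in Gromov's sense if and only if its cohomology embeds in $\Lambda^*\RR^n$.
\end{abstract}
\maketitle

\section{Introduction}

Rational homotopy theory gives lower bounds on the Lipschitz constants of maps into a simply connected space, and Gromov \cite{GrMS,GrQHT} expected such bounds to be sharp. Berdnikov and Manin \cite{BM} confirmed this for \emph{scalable} spaces. Berdnikov, Guth and Manin \cite{BGM} showed that for other formal spaces the loss is only a power of a logarithm. Both papers build efficient maps out of self-maps which rescale cohomology, and these exist only when the space is formal. Here we extend the theory to all simply connected finite complexes.

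\subsection{Nullhomotopies, distortion, ellipticity}
Throughout, $Y$ is a simply connected finite simplicial complex, and $Y_0$ is a formal one with the same rational cohomology ring. We call $H^*(Y;\RR)$ \emph{Euclidean} if it embeds, as a graded algebra, in a finite product of exterior algebras $\Lambda^*\RR^N$. By \cite[Theorem C]{BGM}, this holds exactly when $Y_0$ is scalable.

For a finite complex $X$ and $L\geq1$, let $\Null_{X,Y}(L)$ be the infimum of those $L_1\geq L$ for which every nullhomotopic $L$-Lipschitz map $X\to Y$ has an $L_1$-Lipschitz nullhomotopy $X\times[0,1]\to Y$. This is always $O(L^2)$ \cite{PCDF}, and it can grow like a power greater than $1$ \cite{CDMW,CMW}. The main theorem of \cite{BM} says that a \emph{formal} $Y$ is scalable if and only if $\Null_{X,Y}$ is linear for every $X$. Its authors ask in \cite[\S7]{BM} whether a non-formal space can have linear nullhomotopies, from all domains or even from all spheres.

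The \emph{distortion} of $\alpha\in\pi_n(Y)$ is the largest $N$ for which $N\alpha$ has an $L$-Lipschitz representative, viewed as a function of $L$. Gromov \cite{GrQHT} conjectured that it is $\Theta(L^n)$ exactly when $\alpha$ has nonzero rational Hurewicz image, and that it is $\Omega(L^{n+1})$ otherwise. The second part holds for scalable spaces but fails in general \cite[Theorems B and C]{BM}. To our knowledge the first part has remained open for non-formal spaces.

Finally, a closed oriented Riemannian $n$-manifold is \emph{elliptic} \cite[2.41]{GrMS} if it receives a Lipschitz map $f$ from $\RR^n$ with $\limsup_{r\to\infty} r^{-n}\int_{B_r}f^*d\vol>0$. The elliptic manifolds which are formal and simply connected are characterized in \cite{BGM}, where it is asked whether a non-formal simply connected one exists.

\subsection{Main results}
Our first theorem answers the question of Berdnikov and Manin.

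\begin{thmA} \label{tfae}
  For any simply connected finite complex $Y$, the following are equivalent:
  \begin{enumerate}[(i)]
  \item $H^*(Y;\RR)$ is Euclidean, and $\pi_n(Y)$ and $\pi_n(Y_0)$ have equal rank for every $n$.
  \item $\Null_{X,Y}(L)=O(L)$ for every finite complex $X$.
  \item $\Null_{S^n,Y}(L)=O(L)$ for every $n$.
  \end{enumerate}
  There are non-formal complexes which satisfy these conditions.
\end{thmA}

To describe what happens for other spaces we use the \emph{filtered model} $(\Lambda Z,D)$ of Halperin and Stasheff \cite{HS}, reviewed in \S\ref{S:RHT}. This is a model of $Y$ obtained by perturbing the differential of the minimal model $(\Lambda Z,D_0)$ of $Y_0$. Each generator $z$ has a degree $|z|$, a \emph{depth} $k(z)\geq0$, and a \emph{weight} $w(z)=|z|+k(z)$. Let
\[\Pi_n=(Z^n)^*\cong\pi_n(Y_0)\otimes\RR,\]
and let $F^w\Pi_n$ consist of the functionals which vanish on generators of weight less than $w$. The linear part of $D$ dualizes to a differential $\partial:\Pi_{n+1}\to\Pi_n$ with $\partial F^w\subseteq F^{w+1}$, whose homology is $\pi_*(Y)\otimes\RR$. The condition on ranks in (i) therefore says that $\partial=0$. Put
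\[\mu(L)=\begin{cases}1&\text{if $H^*(Y;\RR)$ is Euclidean,}\\ \log(L+2)&\text{otherwise.}\end{cases}\]

\begin{thmA} \label{exponent}
  For every finite complex $X$ there are a rational number $\nu=\nu(X,Y)\geq1$ and a constant $C$ such that
  \[C^{-1}L^\nu\mu(L)^{-C}\leq\Null_{X,Y}(L)\leq CL^\nu\mu(L)^C.\]
  If $\partial=0$, then $\nu=1$ for every $X$. For $X=S^n$, we have $\nu=1$ if $\partial\Pi_{n+1}=0$, and otherwise
  \[\nu=\max_{0\neq c\in\partial\Pi_{n+1}}\frac{\max\{w:c\in F^w\Pi_n\}}{\max\{v:c\in\partial F^v\Pi_{n+1}\}}>1.\]
\end{thmA}

\begin{thmA} \label{distortion}
  Let $\alpha\in\pi_n(Y)$ have infinite order, and let $w$ be the largest integer such that $\alpha$ is represented by a cycle in $F^w\Pi_n$. Then for $N\geq1$ the least Lipschitz constant of a representative of $N\alpha$ lies between $C^{-1}N^{1/w}$ and $CN^{1/w}\mu(N)^C$. Moreover $w\geq n$, with equality if and only if $\alpha$ has nonzero rational Hurewicz image.
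\end{thmA}

So the first part of Gromov's conjecture is true for every $Y$. The second part is true whenever $H^*(Y;\RR)$ is Euclidean, and is always true up to logarithmic factors. The lower bound on the Lipschitz constant is Gromov's argument, run in the filtered model; Elliott \cite{Ell} obtained bounds of a similar form from iterated integrals. What is new is the matching construction. By \cite[Theorem C]{BM}, the factor $\mu^C$ cannot simply be dropped. We do not determine the correct power of the logarithm in either theorem.

\begin{thmA} \label{elliptic}
  A simply connected closed $n$-manifold $Y$ is elliptic if and only if $H^*(Y;\RR)$ embeds in $\Lambda^*\RR^n$ as a graded algebra.
\end{thmA}

Necessity is \cite[Theorem 2.3]{BGM}, and sufficiency for formal $Y$ is \cite[Theorem C$'$]{BGM}. Theorem \ref{elliptic} shows that the standard non-formal $7$-manifold is elliptic. Manin and Prywes \cite[\S1.7]{MP} suspected that it is not, and reported a sketch of a construction which falls short by a logarithm.

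Behind these results is a way of improving homomorphisms to differential forms. For a homomorphism $\psi:(\Lambda Z,D)\to\Omega^*(X)$, define its \emph{dilatation} and \emph{weighted dilatation} by
\[\Dil(\psi)=\max_z\|\psi(z)\|^{1/|z|},\qquad\Dil^w(\psi)=\max_z\|\psi(z)\|^{1/w(z)}.\]
Manin's shadowing principle \cite{PCDF} turns bounds on dilatation into Lipschitz bounds. Obstruction theory, however, only gives bounds on weighted dilatation. The next theorem closes this gap. For scalable targets a result of this kind appears in \cite[\S10]{BM}.

\begin{thmA} \label{shadow}
  Let $(X,A)$ be a finite simplicial pair and $\kappa>0$. There is a constant $C$ with the following property. If $L\geq1$, $\Dil^w(\psi)\leq L$ and $\Dil(\psi|_A)\leq L$, then $\psi$ is homotopic rel $A$ to a homomorphism $\psi'$ with
  \[\Dil(\psi')\leq CL\mu(L)^C,\]
  through a homotopy on $X\times[0,1]$ of weighted dilatation at most $CL^{1+\kappa}$.
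\end{thmA}

\subsection{Borrowing from the formal case}
On a cube of side $R$, after the natural rescaling, $D$ differs from $D_0$ by $O(1/R)$. So we can solve a problem in $Y_0$ and carry the solution over to $Y$ with a small error. The error is not zero, but it lives at a scale $R^{1-\epsi}$. Repeating this about $\log\log R$ times proves Theorem \ref{shadow} with a loss of $R^{o(1)}$.

To remove the loss, we keep one and the same formal solution in the bulk of the domain at every scale, and confine the corrections to thin layers around a grid. Layered constructions of this sort go back to \cite{Berd} and \cite[\S3]{BGM}. We then precompose with a map of $\RR^n$ which is nearly $1$-Lipschitz and has tiny derivative over the layers. Its construction is in the spirit of Nash--Kuiper corrugation and of Thurston's fragmentation trick.

\subsection{How to read this paper}
Section \ref{S:ex} gives examples. Section \ref{S:RHT} states the results we quote and proves two lemmas in obstruction theory. Sections \ref{S:lossy} and \ref{S:sharp} prove Theorem \ref{shadow}, first with a loss and then without. Section \ref{S:apps} proves Theorems \ref{tfae}--\ref{elliptic}. The map of $\RR^n$ just mentioned is built in Section \ref{S:wrinkle}, which is independent of the rest.

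\section{Non-formal examples} \label{S:ex}

\begin{prop} \label{ex1}
  The complex $Y=(S^3_a\vee S^3_b\vee S^5_s)\cup e^8$, with attaching map $[a,s]+[b,[a,b]]$, is not formal and satisfies condition (i) of Theorem \ref{tfae}.
\end{prop}
\begin{proof}
  The triple product does not affect cup products, so we can take $Y_0=(S^3_a\times S^5_s)\vee S^3_b$, which is scalable. Its rational homotopy is generated under Whitehead products by $a$, $b$ and $s$, and so lies in odd degrees. Hence $\partial=0$ and (i) holds.

  For both spaces, the rational groups $\pi_3$ and $\pi_5$ have bases $a,b$ and $s,[a,b]$. The kernel of the Whitehead product $\pi_3\otimes\pi_5\to\pi_7$ is spanned by $a\otimes s$ for $Y_0$, and by $a\otimes s+b\otimes[a,b]$ for $Y$. These tensors have different ranks, so $Y$ is not rationally equivalent to $Y_0$.
\end{proof}

For formal $Y$ it is enough to test spheres of dimension less than $\dim Y$ \cite[Theorem A]{BM}. In general it is not.

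\begin{prop} \label{ex2}
  Let $Y=(S^4_a\vee S^3_b\vee S^3_c)\cup e^8$, with attaching map $[a,a]+[b,[b,c]]$. Then $\Null_{S^n,Y}(L)=O(L)$ for $n\leq9$, while $\Null_{S^{10},Y}(L)=\Theta(L^{13/12})$.
\end{prop}
\begin{proof}
  Attaching the cell along $[a,a]$ gives $Y_0$, which is rationally $\mathbb HP^2\vee S^3\vee S^3$ and hence scalable. The Quillen models of both spaces are free on $a,b,c,v$, of degrees $3,2,2,7$. Through degree $10$, the terms involving $v$ are spanned by $v$, $[b,v]$, $[c,v]$ and $[a,v]$. In both models the differential is injective on the span of the first three. The differential of $[a,v]$ is zero for $Y_0$ and is $\pm[a,[b,[b,c]]]\neq0$ for $Y$. So the ranks of $\pi_n$ agree for $n\leq9$ and differ for $n=10$. This means that $\partial\Pi_{n+1}=0$ for $n\leq9$ and $\partial\Pi_{11}\neq0$.

  The space $\Pi_{10}$ is spanned by brackets of $a$ with three classes of degree $3$. Weights add under brackets, so these have weight $13$. Since $H^{11}(Y)=0$, all weights in $\Pi_{11}$ are at least $12$. Now apply Theorem \ref{exponent}.
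\end{proof}

\begin{rmk}
  An example with similar behavior is proposed in \S7 of the arXiv version of \cite{BM}, with attaching map $[a,s+[a,b]]$. But $s\mapsto s+[a,b]$ defines a self-equivalence of $S^3\vee S^3\vee S^5$, so that space is homotopy equivalent to the scalable space $(S^3\times S^5)\vee S^3$. Proposition \ref{ex2} can serve in its place.
\end{rmk}

Lastly, let $Y$ be the pullback of the Hopf bundle $S^7\to S^4$ along a degree one map $S^2\times S^2\to S^4$. This $7$-manifold is not formal (see \cite[\S1]{BGM}). Its reduced real cohomology has rank $2$ in degrees $2$ and $5$ and rank $1$ in degree $7$, and the only products are those of Poincar\'e duality. The forms $dx_{12}$, $dx_{13}$, $dx_{34567}$, $dx_{24567}$ generate a copy of this ring in $\Lambda^*\RR^7$. So $Y$ is elliptic by Theorem \ref{elliptic}.

\section{Rational homotopy theory} \label{S:RHT}

The letter $C$ denotes a constant which may change from one occurrence to the next, and which never depends on the parameters $L$, $R$, $K$ or on the maps under discussion.

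\subsection{Flat forms}
We write $\Omega^*(X)$ for Whitney's flat forms on a finite complex and $\|\cdot\|$ for the comass norm. We use the following facts, for which see \cite{Whi} and \cite[\S2]{BM}. Flat forms compute real cohomology. They can be restricted to subcomplexes and glued along them. They pull back along Lipschitz maps, with the local estimate $\|f^*\omega\|\leq\Lip(f)^{\deg\omega}\|\omega\|$. On $X\times[0,T]$ there is a fiberwise integral satisfying
\[d{\textstyle\int_0^t}\omega+{\textstyle\int_0^t}d\omega=\omega-\omega|_{t=0}.\]
An exact form $\omega\in\Omega^*(X,A)$ has a primitive in $\Omega^*(X,A)$ of norm at most $C(X,A)\|\omega\|$; this is the \emph{coisoperimetric inequality}. Finally, a bounded sequence of closed forms has a weakly convergent subsequence, and such limits commute with products.

\subsection{The filtered model}
We extend the following rational constructions to $\RR$.

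\begin{thm}[{\cite[\S3 and Theorem 4.4]{HS}}] \label{HS}
  The minimal model $(\Lambda Z,D_0)$ of $Y_0$ has a second, multiplicative grading by depth, $Z=\bigoplus_{k\geq0}Z_k$, with these properties.
  \begin{enumerate}[(a)]
  \item $D_0$ lowers depth by exactly one, and there is a quasi-isomorphism $(\Lambda Z,D_0)\to H^*(Y;\RR)$ which vanishes in positive depth.
  \item There are a differential $D$, with $D-D_0$ lowering depth by at least two, and a quasi-isomorphism $m:(\Lambda Z,D)\to\Omega^*(Y)$ which induces the same map $\Lambda Z_0\to H^*(Y;\RR)$.
  \item An endomorphism of $(\Lambda Z,D_0)$ which is the identity on cohomology is homotopic to one which differs from the identity by a map lowering depth.
  \end{enumerate}
\end{thm}

Fix a rational bihomogeneous basis of $Z$, whose elements we call generators. There are finitely many in each degree. Since $D_0$ is decomposable and $Y$ is simply connected, induction gives $k(z)\leq|z|-2$. Every monomial of $Dz$ has weight at most $w(z)$, and every monomial of $D_0z$ has weight exactly $w(z)$. So $\rho_t(z)=t^{w(z)}z$ is an automorphism of $(\Lambda Z,D_0)$ for $t>0$.

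A \emph{$D$-map on $X$} is a homomorphism $(\Lambda Z,D)\to\Omega^*(X)$, and $D_0$-maps are defined likewise. A \emph{homotopy of length $T$} is such a map on $X\times[0,T]$; the length is $1$ unless specified. It is \emph{rel $A$} if its restriction to $A\times[0,T]$ is pulled back from $A$. Up to constants in the estimates, a homotopy to the zero map is the same thing as an extension over the cone on $X$.

Fix an $n$-form $\omega$ of integral $1$ on $S^n$, $n\geq2$. For a cycle $c\in\Pi_n$, let $\psi_c$ be the $D$-map which sends $z\in Z^n$ to $c(z)\omega$ and all other generators to zero. Then $c\mapsto\psi_c$ identifies $H_n(\Pi,\partial)=\pi_n(Y)\otimes\RR$ with the homotopy classes of $D$-maps on $S^n$; see \cite[\S\S14--15]{FHT}. The same holds for $D_0$, with $\partial$ replaced by zero. We put $|c|=\max_z|c(z)|^{1/w(z)}$.

We will need to control degree and depth separately. Say that $\psi$ has \emph{size $(K,r)$} if
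\[\|\psi(z)\|\leq K^{|z|}r^{k(z)}\quad\text{for every generator }z.\]
Thus $\Dil(\psi)\leq L$ means size $(L,1)$, and $\Dil^w(\psi)\leq L$ means size $(L,L)$. Pulling back along a $\lambda$-Lipschitz map gives size $(\lambda K,r)$. For $M\geq1$, size $(K,Mr)$ implies size $(MK,r)$. We also put
\[\dist_r(\psi,\theta)=\max_z r^{-k(z)}\|\psi(z)-\theta(z)\|.\]
Here $\psi$ may be a $D$-map and $\theta$ a $D_0$-map.

\subsection{The shadowing principle and formal spaces}

\begin{thm}[{\cite[Theorems 4.1 and 5.7]{PCDF}; for flat forms see \cite[\S6]{BM}}] \label{manin}
  Let $L\geq1$ and $f:X\to Y$.
  \begin{enumerate}[(a)]
  \item If $\psi$ is homotopic to $f^*m$ and $\Dil(\psi)\leq L$, then $f$ is homotopic to a $CL$-Lipschitz map $g$ such that $g^*m$ is joined to $\psi$ by a homotopy of length $1/L$ and dilatation at most $CL$.
  \item If $f$ is nullhomotopic and $L$-Lipschitz, and $f^*m$ has a nullhomotopy of dilatation at most $L$, then $f$ has a $CL$-Lipschitz nullhomotopy.
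  \end{enumerate}
\end{thm}

The sources state this for a minimal model $\mathcal M$. To pass to ours, write $(\Lambda Z,D)=\mathcal M\otimes\Lambda(U\oplus DU)$ \cite[Theorem 14.9]{FHT}, with inclusion $i$ and projection $q$, and replace $m$ by $miq$. Composing with $i$ or $q$ changes dilatation by a bounded factor. The formula $u\mapsto Lt\,\psi(u)$, $u\in U$, defines a homotopy from $\psi iq$ to $\psi$ of length $1/L$ and dilatation at most $CL$. So both parts carry over.

\begin{thm}[\cite{BM,BGM}] \label{formal}
  Let $L\geq1$.
  \begin{enumerate}[(a)]
  \item $\Null_{X,Y_0}(L)\leq CL\mu(L)^C$ for every finite complex $X$.
  \item There are an integer $q\in[L,CL]$ and a $CL\mu(L)^C$-Lipschitz map $r_q:Y_0\to Y_0$ which multiplies each $H^j(Y_0;\RR)$ by $q^j$.
  \end{enumerate}
\end{thm}
In the Euclidean case this is \cite[Theorem C]{BGM} together with \cite[Theorem A]{BM}. Otherwise it is \cite[Theorems B and 3.1]{BGM}.

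\subsection{Obstruction theory}
The first lemma is a relative form of the standard quantitative lifting argument; compare \cite[\S6]{BM}. It holds equally for $D_0$-maps.

\begin{lem} \label{lift}
  Let $(X,A)$ be a finite pair, with $A$ possibly empty. Let $B\subset\Omega^*(X)$ be a differential subalgebra such that $B\subset\Omega^*(X)$ and $B|_A\subset\Omega^*(A)$ are quasi-isomorphisms, and let $W_A\subset B|_A$ be finite-dimensional. Then there are a finite-dimensional $W\subset B$ and a constant $C$ with the following property. If $\Dil^w(\psi)\leq L$, $L\geq1$, and $\psi(Z)|_A\subset W_A$, then $\psi$ is homotopic rel $A$ to a map $\ph$ with $\ph(Z)\subset W$, by a homotopy of weighted dilatation at most $CL$.
\end{lem}
\begin{proof}
  Let $I=\ker(B\to B|_A)$, so that $I\subset\Omega^*(X,A)$ is a quasi-isomorphism. Fix linear choices of lifts $B|_A\to B$, of primitives in $I$, and of representatives for $H^*(I)$. We build the homotopy $\Psi$ and its endpoint $\ph$ by induction on depth. Given $z$, put
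  \[\omega=\psi(z)+{\textstyle\int_0^1}\Psi(Dz),\]
  so that $d\omega=\ph(Dz)$ and $\omega|_A=\psi(z)|_A$. Let $b_0\in B$ lift $\psi(z)|_A$. Then $\ph(Dz)-db_0$ lies in $I$ and is exact in $\Omega^*(X,A)$, so it has a primitive $b_1\in I$. The closed form $\omega-b_0-b_1$ vanishes on $A$, and so equals $b_2+d\gamma$ with $b_2\in I$ a chosen representative and $\gamma\in\Omega^*(X,A)$. Set
  \[\ph(z)=b_0+b_1+b_2,\qquad\Psi(z)=\psi(z)+{\textstyle\int_0^t}\Psi(Dz)-d(t\gamma).\]
  The monomials of $Dz$ have weight at most $w(z)$, so $\|\Psi(Dz)\|\leq CL^{w(z)}$. Each $b_i$ is the value of a fixed linear map on a fixed finite-dimensional space. Hence the $b_i$ lie in a fixed finite-dimensional space and have norm at most $CL^{w(z)}$. The coisoperimetric inequality gives the same bound for $\gamma$.
\end{proof}

Taking $B=\RR\oplus\RR\omega$ on $S^n$, we see that a map of weighted dilatation at most $L$ is homotopic to some $\psi_c$ with $|c|\leq CL$, by a homotopy of weighted dilatation at most $CL$.

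The second lemma moves between $D$ and $D_0$.

\begin{lem} \label{perturb}
  Let $R,K\geq1$, and let $h:X\times[0,R]\to X$ be a $C_0$-Lipschitz strong deformation retraction onto $A$. Let each of $E,E'$ be either $D_0$ or $D$. Suppose $\theta$ is an $E$-map on $X$ of size $(K,R)$, and $\chi$ is an $E'$-map on $A$ with $\dist_R(\chi,\theta|_A)\leq\eta$, where $1/R\leq\eta\leq1$. Then $\chi$ extends to an $E'$-map on $X$ with
  \[\dist_R(\chi,\theta)\leq CK^C\eta,\]
  where $C$ depends only on $Y$, $C_0$ and $\dim X$.
\end{lem}
\begin{proof}
  We induct on depth. Let $z$ have depth $k$, and consider the closed form
  \[\omega=\chi(E'z)-\theta(Ez)=(\chi-\theta)(E'z)+\theta((E'-E)z).\]
  Since $E'z$ has depth at most $k-1$, the first term on the right has norm at most $CK^C\eta R^{k-1}$. Since $(E'-E)z$ has depth at most $k-2$, the second has norm at most $CK^CR^{k-2}\leq CK^C\eta R^{k-1}$. The form $\alpha=\chi(z)-\theta(z)|_A$ on $A$ satisfies $d\alpha=\omega|_A$. Define
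  \[\chi(z)=\theta(z)+h_R^*\alpha-{\textstyle\int_0^R}h^*\omega,\]
  where $h_R:X\to A$ is the retraction. This has the given restriction to $A$, satisfies $d\chi(z)=\chi(E'z)$, and differs from $\theta(z)$ by at most $CK^C\eta R^k$.
\end{proof}

In particular, taking $A$ to be a vertex, a map of either kind and of size $(K,R)$ on a cube of side $R$ lies within $\dist_R\leq CK^C/R$ of a map of the other kind.

\section{Efficient maps with a small loss} \label{S:lossy}

In this section and the next we fix $n$. Domains have dimension at most $n$ and homotopies at most $n+1$, so the generators that matter have depth at most $n-1$. Put $\epsi=1/(10n)$. The scale $R$ is always a power of $2$, and $R'$ denotes the least power of $2$ which is at least $R^{1-\epsi}$. Then
\begin{equation} \label{rescale}
  \dist_{R'}(\psi,\theta)\leq R^{1/10}\dist_R(\psi,\theta).
\end{equation}
We write $O^*(t)$ for a quantity bounded by $C\mu(R)^Ct$. In the Euclidean case this is just $O(t)$.

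\subsection{The formal case}
We first restate Theorem \ref{formal} in terms of forms with real coefficients.

\begin{lem} \label{bubble}
  If $c\in\Pi_j$ and $|c|\leq L$, $L\geq1$, then $\psi_c$ is homotopic to a $D_0$-map on $S^j$ of dilatation at most $CL\mu(L)^C$.
\end{lem}
\begin{proof}
  Let $m_0$ be the minimal model of $Y_0$. Choose a basis $\alpha_i$ of $\Pi_j$, homogeneous of weights $w_i$ and represented by Lipschitz maps $f_i:S^j\to Y_0$. Take $r_q$ from Theorem \ref{formal}(b). By Theorem \ref{HS}(c), $r_q$ multiplies $\alpha_i$ by $q^{w_i}$ modulo higher weights. So for $0<t\leq1$, the $D_0$-map $(r_qf_i)^*m_0\rho_t$ has class $(tq)^{w_i}\alpha_i$ modulo higher weights, and its dilatation is at most $CL\mu(L)^C$.

  Using a reflection to change signs and a pinch map to add, we obtain a map of dilatation at most $CL\mu(L)^C$ whose class $c_1$ agrees with $c$ through the lowest weight occurring in $c$. By Lemma \ref{lift}, $|c-c_1|\leq CL\mu(L)^C$. Now repeat with $c-c_1$. There are only finitely many weights.
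\end{proof}

\begin{lem} \label{formalcube}
  Let $Q$ be a cube of side $R$, and $1\leq r\leq R$. Let $\theta$ be a $D_0$-map on $Q$ of size $(O^*(1),R)$ whose restriction to $\partial Q$ has size $(O^*(1),r)$. Then $\theta$ is homotopic rel $\partial Q$ to a $D_0$-map of size $(O^*(1),r)$, by a homotopy of length $R$ and size $(O^*(1),R)$.
\end{lem}
\begin{proof}
  Let $j=\dim Q$. If $j\leq2$, only generators of depth zero matter and there is nothing to do. Otherwise, replace $\theta$ by $\theta\rho_{1/r}$ and rescale $Q$ to a unit cube. Then $\Dil^w(\theta)\leq L$ and $\Dil(\theta|_{\partial Q})\leq L$, with $L=O^*(R/r)$. We need a homotopy of weighted dilatation $O^*(L)$ to a map of dilatation $O^*(L)$.

  The map $\theta|_{\partial Q}$ is nullhomotopic. Theorem \ref{manin}(a), applied to $Y_0$, joins it to the pullback along a nullhomotopic $CL$-Lipschitz map. Theorem \ref{formal}(a) fills that map. Together these give an extension $\theta_1$ of $\theta|_{\partial Q}$ over $Q$ of dilatation $O^*(L)$.

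  Gluing $\theta$ to $\theta_1$ gives a map on $S^j$, whose class $c$ satisfies $|c|=O^*(L)$ by Lemma \ref{lift}. Using a pinch map $Q\to Q\vee S^j$, add to $\theta_1$ a sphere from Lemma \ref{bubble} which cancels this class. The result $\theta_2$ has dilatation $O^*(L)$. Now $\theta$ and $\theta_2$ define a map on $\partial(Q\times[0,1])$ of class zero. By Lemma \ref{lift}, it extends over $Q\times[0,1]$ with weighted dilatation $O^*(L)$.
\end{proof}

\subsection{Changing scale}
A cubical complex has \emph{mesh} $R$ if its cells are Euclidean cubes of side $R$.

\begin{prop} \label{reduce}
  Let $(X,A)$ be a cubical pair of mesh $R$ and dimension at most $n$, and let $K\geq1$. Let $\psi$ be a map on $X$ of size $(K,R)$.
  \begin{enumerate}[(a)]
  \item If $\psi$ is a $D_0$-map of size $(K,1)$ on $A$, then it is homotopic rel $A$ to one of size $(MK,1)$, with $M=O^*(1)$.
  \item If $\psi$ is a $D$-map of size $(K,R')$ on $A$, then it is homotopic rel $A$ to one of size $(MK,R')$, with $M=O^*(1)$.
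  \item If $\psi$ is a $D$-map of size $(K,1)$ on $A$, and $\kappa>0$, then it is homotopic rel $A$ to one of size $(MK,1)$, with $M=C_\kappa R^\kappa$.
  \end{enumerate}
  In each case the homotopy has length $R$ and size $(MK,R)$. The constants do not depend on $(X,A)$ or $K$.
\end{prop}
\begin{proof}
  For bounded $R$ the constant homotopy works, so assume $R$ is large. We may assume $K=1$: round $K$ up to an integer, multiply the metric by $K$, and subdivide to mesh $R$ again.

  For (a) and (b) we work one skeleton at a time. A homotopy of length $R$ on $A\cup X^{(j)}$ extends to $X$ by pulling back along the standard retraction
  \[X\times[0,R]\to X\times\{0\}\cup(A\cup X^{(j)})\times[0,R],\]
  whose Lipschitz constant on each cell depends only on $n$. So it is enough to treat one cube $Q$ rel its boundary, with $O^*(1)$ in place of $K$. For (a) this is Lemma \ref{formalcube}.

  For (b), Lemma \ref{perturb} gives a $D_0$-map $\theta$ on $Q$ with $\dist_R(\psi,\theta)=O^*(1/R)$. It has size $(O^*(1),R)$, and by \eqref{rescale} its restriction to $\partial Q$ has size $(O^*(1),R')$. Lemma \ref{formalcube} gives a homotopy $\Theta$ rel $\partial Q$ from $\theta$ to a map of size $(O^*(1),R')$. Apply Lemma \ref{perturb} to $\Theta$ and the pair
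  \[\bigl(Q\times[0,R],\ Q\times\{0\}\cup\partial Q\times[0,R]\bigr),\]
  with $\chi$ pulled back from $\psi$. We get a homotopy $\Psi$ of $D$-maps rel $\partial Q$, starting at $\psi$, with $\dist_R(\Psi,\Theta)=O^*(1/R)$. By \eqref{rescale}, it ends at a map of size $(O^*(1),R')$.

  For (c), apply (b) at meshes $R,R',R'',\ldots$ until the mesh is bounded. There are $O(\log\log R)$ steps, each costing a factor of at most $C(\log R)^C$, so the total cost is $R^{o(1)}$. The lengths of the homotopies sum to at most $2R$.
\end{proof}

\section{Proof of Theorem \ref{shadow}} \label{S:sharp}

The loss in Proposition \ref{reduce}(c) is harmless if it occurs only near a grid, because of the following lemma. It is proved in \S\ref{S:wrinkle}. Let $\Gamma\subset\RR^n$ be the set of points with at least one integer coordinate.

\begin{lem} \label{wrinkle}
  There is an $a=a(n)\geq2$ such that for every sufficiently small $\eta>0$ there is a $(1+\eta)$-Lipschitz map $g:\RR^n\to\RR^n$ which moves points by at most $\eta$, and which is locally $\eta$-Lipschitz on the preimage of the open $\eta^a$-neighborhood of $\Gamma$.
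\end{lem}

Put $\lambda=\epsi/(2a)$. For a large power of two $S$, let $g_S(x)=Sg(x/S)$, where $g$ corresponds to $\eta=S^{-\lambda}$. This map moves points by at most $S^{1-\lambda}$. It is locally $S^{-\lambda}$-Lipschitz over the $S^{1-\epsi/2}$-neighborhood of $S\Gamma$, and $S^{1-\epsi/2}>S'$.

\subsection{Gluing cubes}

\begin{lem} \label{glue}
  Let $S$ be a large power of $2$, let $A\subset X\subset\RR^n$ be finite unions of $n$-cubes of the grid $S\Gamma$, and let $K\geq G\geq1$. Let $\psi$ be a $D$-map on $X$, of size $(G,1)$ on $A$. Suppose that on each cube $P$ not in $A$ there is a homotopy of length $S'$ and size $(K,S')$ from $\psi|_P$ to a map of size $(G,1)$. Given $\kappa>0$, put $K^*=C_\kappa S^\kappa K$.

  Then $\psi$ is homotopic rel $A$, by a homotopy of length $S'$ and size $(K^*,S')$, to a map $\psi^*$ of size $(K^*,1)$. If $K^*\leq S^\lambda G$, then $g_S^*\psi^*$ has size $((1+CS^{-\lambda})G,1)$ on the preimage of the interior of $X$.
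\end{lem}
\begin{proof}
  Let $P^-\subset P$ be the concentric cube of side $S-2S'$. Define $e:P\to P\times[0,S']$ as follows. It maps $P^-$ homothetically onto $P\times\{S'\}$. A point at distance $t\leq S'$ from $\partial P$ goes to $(y,t)$, where $y$ is its radial projection to $\partial P$. Then $e$ is $C$-Lipschitz, agrees with $x\mapsto(x,0)$ on $\partial P$, and is within $CS'$ of that map everywhere. So the straight-line homotopy between the two, parametrized by $[0,S']$, is $C$-Lipschitz.

  Pull the given homotopies back along these straight-line homotopies. The results are rel $\partial P$, so they fit together into a homotopy of $\psi$ rel $A$, of size $(CK,S')$. Its endpoint has size $((1+4S'/S)G,1)$ on $A_1=A\cup\bigcup P^-$. The pair $(X,A_1)$ is cubical of mesh $S'$, and Proposition \ref{reduce}(c) applied to it produces $\psi^*$.

  Every interior point of $X$ lies in the interior of $A_1$ or within $S'$ of $S\Gamma$. Over points of the first kind, $g_S^*\psi^*$ has size $((1+S^{-\lambda})(1+4S'/S)G,1)$. Over points of the second kind it has size $(S^{-\lambda}K^*,1)$. Since $S'/S\leq2S^{-\lambda}$, the last claim follows.
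\end{proof}

\subsection{Approximating a formal map}
The next proposition is the main step. It shows that an efficient $D_0$-map can be imitated by an efficient $D$-map at the cost of a constant, whether or not the cohomology is Euclidean.

\begin{prop} \label{approx}
  For every $\kappa>0$ there is a constant $G$ with the following property. Let $Q$ be an $n$-cube of side $R$, let $\theta$ be a $D_0$-map on $Q$ of size $(1,1)$, and let $\psi$ be a $D$-map with $\dist_R(\psi,\theta)\leq R^{-1/2}$. Then there is a homotopy of length $R'$ and size $(GR^\kappa,R')$ from $\psi$ to a $D$-map of size $(G,1)$.
\end{prop}
\begin{proof}
  We may assume $\kappa<\lambda/2$. We prove the statement by induction on $R$, with constants $G_R\geq2$ which we then show are bounded. Fix a large threshold $R_0$. The conditions imposed on it below will not involve the $G_R$. For $R\leq R_0$, take the constant homotopy and $G_R=2R_0$.

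  Let $R>R_0$ and $S=R'$, and divide $Q$ into cubes $P$ of side $S$. On each $P$, Lemma \ref{perturb} gives a $D$-map $\psi_P$ with
  \[\dist_S(\psi_P,\theta)\leq C/S\leq S^{-1/2}\leq R^{-2/5}.\]
  By \eqref{rescale}, also $\dist_S(\psi|_P,\theta)\leq R^{-2/5}$.

  Let $v$ be a vertex of $P$. The product $P\times[0,S]$ has a $C$-Lipschitz strong deformation retraction, in time $S$, onto $P\times\{0,S\}\cup\{v\}\times[0,S]$. On this subcomplex define a $D$-map by $\psi|_P$ at one end, $\psi_P$ at the other, and zero on the edge. Lemma \ref{perturb} extends it to a homotopy which is within $\dist_S\leq CR^{-2/5}$ of the constant homotopy at $\theta$.

  Compress this homotopy to length $S'$. This leaves the constant homotopy unchanged and multiplies other norms by at most $S/S'$. The two homotopies now satisfy
  \[\dist_{S'}\leq CR^{-2/5}(S/S')^n\leq CR^{-3/10}\leq1,\]
  so ours has size $(2,S')$. Follow it by the homotopy which the inductive hypothesis provides for $\psi_P$, and compress time by a factor of $2$. We obtain a homotopy of length $S'$ and size $(2G_SS^\kappa,S')$ from $\psi|_P$ to a map of size $(G_S,1)$.

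  Apply Lemma \ref{glue} to $X=Q$, with $A$ empty and with exponent $\kappa\epsi/2$. Since $S\leq2R^{1-\epsi}$, it gives a map $\psi^*$ with
  \[K^*=CS^{\kappa+\kappa\epsi/2}G_S\leq CR^{\kappa(1-\epsi/2)}G_S\leq S^\lambda G_S.\]
  Let $s$ be the homothety of $Q$ onto the concentric cube of side $R-2S$. Then $g_S\circ s$ maps $Q$ into its interior, and $(g_S\circ s)^*\psi^*$ has size $(G_R,1)$ with
  \[G_R=(1+CS^{-\lambda})G_S.\]
  The map $g_S\circ s$ moves points by at most $CS$, so the straight-line homotopy to it from the identity, parametrized by $[0,S]$, is $C$-Lipschitz. Altogether we have a homotopy of length $S=R'$ and size $(CK^*,R')$. For large $R_0$ we have $CK^*\leq G_RR^\kappa$, which completes the induction.

  The scales $R',R'',\ldots$ used in the recursion are distinct powers of $2$. Therefore
  \[G_R\leq2R_0\prod_{i\geq0}(1+C2^{-i\lambda})<\infty.\qedhere\]
\end{proof}

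\subsection{Conclusion of the proof}
We may assume that $L$ is large and that $\kappa<\lambda/3$. We will bound the homotopy by $CL^{1+3\kappa}$, which suffices.

Embed $X$ linearly in some $\RR^n$. Using regular neighborhoods, choose a Lipschitz map $p$ from a neighborhood of $X$ to $X$ which takes a neighborhood of $A$ into $A$, and such that $p|_X$ is Lipschitz homotopic to the identity rel $A$. In a fine enough grid there are unions of $n$-cubes $A'\subset X'$ which are neighborhoods of $A$ and $X$, with $p$ defined on $X'$ and $p(A')\subset A$. Replace $\psi$ by $p^*\psi$, and rescale so that the mesh is a power of two $R$ with $CL\leq R\leq2CL$. Then $\psi$ has size $(1,R)$ on $X'$ and size $(1,1)$ on $A'$. For some fixed $\beta>0$, the sets $X'$ and $A'$ contain the $3\beta R$-neighborhoods of $X$ and $A$.

By Proposition \ref{reduce}(b), we can homotope $\psi$ rel $A'$ to a map $\psi_1$ of size $(O^*(1),R')$. Consider a cube $Q$ of $X'$ which is not in $A'$. Lemma \ref{perturb} gives a $D_0$-map on $Q$ within $\dist_R=O^*(1/R)$ of $\psi_1$. By \eqref{rescale}, it also has size $(O^*(1),R')$. Proposition \ref{reduce}(a), applied to $Q$ with mesh $R'$, gives a homotopy of length $R'$ and size $(O^*(1),R')$ from it to a $D_0$-map $\theta$ of size $(M,1)$. Here $M=O^*(1)$, and we take $M$ to be a power of $2$. Now apply Lemma \ref{perturb}, at scale $R$, to this homotopy and the pair $(Q\times[0,R'],Q\times\{0\})$. Using \eqref{rescale} again, we get a homotopy of length $R'$ and size $(O^*(1),R')$ from $\psi_1|_Q$ to a $D$-map $\psi_2$ with $\dist_R(\psi_2,\theta)=O^*(1/R)$.

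After multiplying the metric of $Q$ by $M$, the map $\theta$ has size $(1,1)$ and $\dist_{MR}(\psi_2,\theta)\leq(MR)^{-1/2}$. So Proposition \ref{approx} applies. Scaling back and using $(MR)'\leq MR'$, we obtain a homotopy of length $R'$ and size $(O^*(R^\kappa),R')$ from $\psi_1|_Q$ to a map of size $(O^*(1),1)$.

Lemma \ref{glue}, with $S=R$, now homotopes $\psi_1$ rel $A'$ to a map $\psi^*$ with $K^*=O^*(R^{2\kappa})\leq R^\lambda$. Hence $g_R^*\psi^*$ has size $(O^*(1),1)$. To keep $A$ fixed, put
\[\tilde g(x)=x+\chi(x)(g_R(x)-x),\qquad\chi(x)=\min\{1,\dist(x,A)/\beta R\},\]
with $\chi=1$ if $A$ is empty. This map is $C$-Lipschitz and moves points by less than $\beta R$. It sends the $2\beta R$-neighborhood of $A$ into $A'$, where $\psi^*$ has size $(1,1)$, and it agrees with $g_R$ outside the $\beta R$-neighborhood. So $\psi'=\tilde g^*\psi^*|_X$ has size $(O^*(1),1)$. The straight-line homotopy from the identity to $\tilde g$ fixes $A$ and keeps $X$ inside $X'$.

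All the homotopies used have length at most $R$ and size $(O^*(R^{2\kappa}),R)$. Undoing the initial rescaling gives both estimates of the theorem. \qed

\section{Proofs of Theorems \ref{tfae}--\ref{elliptic}} \label{S:apps}

\subsection{Distortion}
We prove Theorem \ref{distortion}. Let $c\in F^w\Pi_n$ be a cycle representing $\alpha$. Then $\Dil^w(\psi_{Nc})\leq CN^{1/w}$. Theorems \ref{shadow} and \ref{manin}(a) give a representative of $N\alpha$ with Lipschitz constant at most $CN^{1/w}\mu(N)^C$.

Conversely, suppose $N\alpha$ has an $L$-Lipschitz representative, $L\geq1$. Lemma \ref{lift} gives a cycle $c'$ homologous to $Nc$ with $|c'|\leq CL$. By the choice of $w$, there is a linear functional $\ell$ on $\Pi_n$ which vanishes on $F^{w+1}\Pi_n+\partial\Pi_{n+1}$ and has $\ell(c)=1$. Then $N=\ell(c')\leq CL^w$. The case $L<1$ follows by taking $L=1$, since Lipschitz constants of essential maps are bounded away from zero.

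Finally, the generators of degree $n$ and weight $n$ are those in $Z_0$. As $Z_0$ generates the cohomology ring, $w=n$ exactly when $\alpha$ pairs nontrivially with $H^n(Y;\RR)$. \qed

\subsection{Sizes of nullhomotopies}
We prove Theorem \ref{exponent} by comparing $\Null=\Null_{X,Y}$ with a finite-dimensional problem. Let $B$ be the algebra of piecewise polynomial forms on the cone over $X$. Apply Lemma \ref{lift} to $X$ and $B|_X$, obtaining a space $W$. Apply it again to the cone relative to $X$, with $W$ as the boundary space, obtaining $W'\subset B$. Measure weighted dilatation of maps into $W$ and $W'$ using Euclidean norms on these spaces. Define
\[\mathcal A(L)=\max\Bigl\{L,\ \sup_\ph\inf_\Phi\Dil^w(\Phi)\Bigr\}.\]
Here $\Phi$ runs over the extensions of $\ph$ to the cone with $\Phi(Z)\subset W'$, and $\ph$ runs over the $D$-maps with $\ph(Z)\subset W$ and $\Dil^w(\ph)\leq L$ which have such an extension. By Lemma \ref{lift}, every nullhomotopic $\ph$ with $\ph(Z)\subset W$ has one.

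Given such a $\ph$, Theorems \ref{shadow} and \ref{manin}(a) join it to $g^*m$ for a nullhomotopic $CL\mu(L)^C$-Lipschitz map $g$. Follow this by a nullhomotopy of $g$, and apply Lemma \ref{lift} rel $X$. For any $\kappa>0$ this gives
\begin{equation} \label{lower}
  \mathcal A(L)\leq CL^{1+\kappa}+C\Null(CL\mu(L)^C).
\end{equation}
In particular $\mathcal A$ is finite. It is semialgebraic by the Tarski--Seidenberg theorem, and so $\mathcal A(L)=\Theta(L^\nu)$ for a rational number $\nu\geq1$. If $\nu>1$, then \eqref{lower} with $1+\kappa<\nu$ gives the lower bound of the theorem. If $\nu=1$, the lower bound is trivial.

For the upper bound, let $f$ be nullhomotopic and $L$-Lipschitz. Lemma \ref{lift} joins $f^*m$ to some $\ph$ as above with $\Dil^w(\ph)\leq CL$. So $f^*m$ extends over the cone with weighted dilatation at most $CL^\nu$. Theorem \ref{shadow}, applied rel $X$, improves this to an extension of dilatation at most $CL^\nu\mu(L)^C$. Now use Theorem \ref{manin}(b).

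\subsubsection*{Spheres}
For $X=S^n$, $n\geq2$, we can run the same argument with $B$ spanned by $1$, $\tilde\omega$ and $d\tilde\omega$, where $\tilde\omega$ extends $\omega$ over the ball. Then $\ph=\psi_c$. An extension sends $z\in Z^n$ to $c(z)\tilde\omega$ and $z\in Z^{n+1}$ to $b(z)\,d\tilde\omega$, where $\partial b=c$. So
\[\mathcal A(L)=\Theta\Bigl(L+\sup_{c\in\partial\Pi_{n+1},\,|c|\leq L}\ \inf_{\partial b=c}|b|\Bigr).\]
This is linear if $\partial\Pi_{n+1}=0$. Otherwise write $w(c)/v(c)$ for the fraction in the theorem, and $\nu_0$ for its maximum.

Choose a basis $c_i$ of $\partial\Pi_{n+1}$ adapted to the filtration, and elements $b_i\in F^{v(c_i)}\Pi_{n+1}$ with $\partial b_i=c_i$. If $c=\sum t_ic_i$ and $|c|\leq L$, then $|t_i|\leq CL^{w(c_i)}\leq CL^{\nu_0v(c_i)}$. Hence $|\sum t_ib_i|\leq CL^{\nu_0}$.

Conversely, let $c$ attain the maximum. Choose a functional $\ell$ which vanishes on $\partial F^{v(c)+1}\Pi_{n+1}$ and has $\ell(c)=1$. We have $|L^{w(c)}c|\leq CL$, and if $\partial b=L^{w(c)}c$, then $L^{w(c)}=\ell(\partial b)\leq C(1+|b|)^{v(c)}$. Thus $\nu=\nu_0$.

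\subsubsection*{The case $\partial=0$}
Here $D$ is decomposable. By Theorems \ref{shadow} and \ref{manin}(b), it suffices to show that a nullhomotopic $D$-map $\psi$ on $X$ with $\Dil^w(\psi)\leq L$ has a nullhomotopy of weighted dilatation at most $CL$. We kill generators in order of degree, as in \cite[\S5]{PCDF}.

Suppose that $\psi$ vanishes on $Z^{<j}$, and let $z\in Z^j$. Then $Dz\in\Lambda Z^{<j}$, so $\psi(z)$ is closed. We claim that it is exact. Let $\Psi$ be any nullhomotopy of $\psi$. It maps $\Lambda Z^{<j}$ into
\[\RR\oplus\Omega^*(X\times[0,1],X\times\{0,1\}).\]
This algebra has a quasi-isomorphic subalgebra with trivial products, spanned by $1$ and the forms $dt\wedge\xi$, where $\xi$ runs over representatives of a basis of $H^*(X;\RR)$. By the lifting lemma for Sullivan algebras \cite[\S12]{FHT}, the restriction of $\Psi$ factors through this subalgebra up to homotopy. As $Dz$ is a decomposable cocycle, $\Psi(Dz)=d\gamma$ for some $\gamma$ vanishing at both ends. The closed form $\Psi(z)-\gamma$ restricts to $\psi(z)$ at one end and to zero at the other, proving the claim.

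Choose primitives $\gamma_z$ for these forms by the coisoperimetric inequality. Define a homotopy $\Psi_j$ which is zero on $Z^{<j}$, equals $\psi(z)-d(t\gamma_z)$ on $z\in Z^j$, and is given inductively by $\psi(z)+\int_0^t\Psi_j(Dz)$ on generators of higher degree. It has weighted dilatation at most $CL$ and ends at a map which vanishes on $Z^{\leq j}$. After $\dim X$ steps we reach the zero map. \qed

\subsection{Linear nullhomotopies}
We prove Theorem \ref{tfae}. The implication (i)~$\Rightarrow$~(ii) is part of Theorem \ref{exponent}, (ii)~$\Rightarrow$~(iii) is trivial, and the non-formal example is Proposition \ref{ex1}. If (iii) holds, then $\partial=0$ by Theorem \ref{exponent}. It remains to show that $H=H^*(Y;\RR)$ is Euclidean.

Suppose not. Then there is a nonzero homogeneous $x\in H$ which is killed by every graded homomorphism to an exterior algebra. Choose $x$ of least degree, say $n+1$. An indecomposable class of degree $j$ is always detected by a homomorphism to $\RR\oplus\Lambda^j\RR^j$. So $x$ is decomposable; in particular $n\geq3$, and $x$ vanishes on $\pi_{n+1}(Y)$.

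The cohomology of the skeleton $Y'=Y^{(n)}$ is Euclidean. Indeed, it is the sum of $H/H^{>n}$ and a space of indecomposable classes of degree $n$. A class of degree $j\leq n$ in $H$ is detected in some $\Lambda^*\RR^N$, hence, after restricting to a subspace, in $\Lambda^*\RR^j$. Such a homomorphism factors through $H/H^{>n}$.

Choose an integral cellular $(n+1)$-cycle $\zeta$ with $\langle x,\zeta\rangle\neq0$. View it as an element of $\pi_{n+1}(Y^{(n+1)},Y')$, with boundary $\alpha\in\pi_n(Y')$. Since $\zeta$ is a cycle, $\alpha$ has zero Hurewicz image. By Theorem \ref{distortion} applied to $Y'$, for each integer $L\geq1$ there is a $CL$-Lipschitz map $S^n\to Y'$ representing $L^{n+1}\alpha$. It is nullhomotopic in $Y$, so by (iii) it extends to a $CL$-Lipschitz map $f_L:D^{n+1}\to Y$.

Choose closed forms $\omega_y$ representing the classes $y\in H$, depending linearly on $y$, with $\omega_x$ vanishing on $Y'$. The class of $f_L$ in $\pi_{n+1}(Y,Y')$ differs from $L^{n+1}\zeta$ by an element coming from $\pi_{n+1}(Y)$. Therefore
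\[\int f_L^*\omega_x=L^{n+1}\langle x,\zeta\rangle.\]
We finish with the scaling limit argument of \cite{BM}. Along a subsequence, the forms $L^{-|y|}f_L^*\omega_y$ converge weakly to forms $h(y)$. If $\omega_y\omega_{y'}-\omega_{yy'}=d\gamma$, then $L^{-|y|-|y'|}f_L^*\gamma\to0$ uniformly. So $h$ is a ring homomorphism, and $\int h(x)\neq0$. Evaluating at a suitable point gives a homomorphism $H\to\Lambda^*\RR^{n+1}$ which does not kill $x$, a contradiction. \qed

\subsection{Ellipticity}
We prove the new direction of Theorem \ref{elliptic}. An embedding $H^*(Y;\RR)\to\Lambda^*\RR^n$, composed with the map of Theorem \ref{HS}(a), gives a $D_0$-map $\theta$ on $\RR^n$ with constant coefficients. Let $\xi\in\Lambda Z_0$ represent the class of $d\vol$. After a linear change of coordinates, $\theta$ has size $(1,1)$ and $\theta(\xi)=c\,dx_1\cdots dx_n$ with $c>0$.

Let $Q$ be a cube of large side $R$. Lemma \ref{perturb} gives a $D$-map $\psi$ on $Q$ with $\dist_R(\psi,\theta)\leq C/R$. Proposition \ref{approx}, with $\kappa<\epsi/n$, homotopes it to a map $\psi'$ of size $(G,1)$. Since $\xi$ is closed and has depth zero, Stokes' theorem gives
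\[\int_Q\psi'(\xi)=\int_Q\psi(\xi)+O(R^{n-1}R'R^{n\kappa})=(c+o(1))R^n.\]
Apply Theorem \ref{manin}(a) to the unit cube, with $L=GR$, and scale back. We get a $C$-Lipschitz map $f_R:Q\to Y$ such that $f_R^*m$ is joined to $\psi'$ by a homotopy of bounded length and dilatation. As $m(\xi)-d\vol$ is exact, it follows that $\int_Qf_R^*d\vol=(c+o(1))R^n$.

Extend $f_R$ to $\RR^n$ by nearest-point projection. The space $\mathcal L$ of $C$-Lipschitz maps $\RR^n\to Y$ is compact and metrizable, and $\RR^n$ acts on it by translations. The function $J(f)=\int_{[0,1]^n}f^*d\vol$ is continuous on $\mathcal L$ by Stokes' theorem, since nearby maps are joined by short Lipschitz homotopies. Average the translates of $f_R$ over $Q$ and take a weak limit as $R\to\infty$. This gives an invariant probability measure on $\mathcal L$ for which $J$ has mean $c$. By Wiener's ergodic theorem \cite{Wie}, the averages of $J$ over large balls converge almost everywhere to a function of mean $c$. So some $f\in\mathcal L$ has $\lim_{r\to\infty}r^{-n}\int_{B_r}f^*d\vol>0$. \qed

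\section{Contracting over a grid} \label{S:wrinkle}

It remains to prove Lemma \ref{wrinkle}. It is enough to prove it with $1+O(\eta)$ and $O(\eta)$ in place of the bounds $1+\eta$ and $\eta$, since we can then replace $\eta$ by $\eta^2$ and double $a$. We induct on $n$.

For $n=1$, let $\sigma$ be the piecewise linear homeomorphism of $\RR$ which commutes with integer translations and maps $[-\eta,\eta]$ and $[\eta,1-\eta]$ affinely onto $[-\eta^2,\eta^2]$ and $[\eta^2,1-\eta^2]$. This works with $a=2$.

\subsection{One family of hyperplanes}
Let $n\geq2$, write points as $(x,t)\in\RR^{n-1}\times\RR$, and let $a=a(n-1)$. We first treat the hyperplanes $t\in\ZZ$. The idea is to cut a hyperplane into tiny cubes and to push across them a few at a time, magnifying each cube while we cross it. The walls between the cubes are handled by induction.

Put
\[m=2\lceil\eta^{-2}\rceil,\qquad J=m^{n-1},\qquad s=\frac{2\eta}{(2J+1)m},\qquad\tau=\eta^{a+1}s.\]
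Then $\tau\geq\eta^b$ for some $b=b(n)$. Divide $\RR^{n-1}$ into cubes of side $s$, and sort them into $J$ classes according to their position modulo $m$. Let $N$ be the open $\eta^as$-neighborhood of the walls of these cubes. We use three ingredients.
\begin{itemize}
\item Let $u$ be the map of the lemma in dimension $n-1$, rescaled to mesh $s$. It moves points by at most $\eta s$ and is locally $\eta$-Lipschitz on $u^{-1}(N)$.
\item For each class $i$, let $v_i$ be the map which applies $\sigma$ in every coordinate, rescaled to period $ms$ and centered on the cubes of class $i$. It is $(1+O(\eta))$-Lipschitz and moves points by $O(\eta ms)$. Since $\eta^2ms\geq2s$, it is locally $\eta$-Lipschitz at any point which it sends within distance $s$ of a cube of class $i$.
\item Let $\beta_1,\ldots,\beta_J$ be a partition of unity such that $\beta_i=1$ on the cubes of class $i$ outside $N$. Using products of cutoffs in each coordinate, we can make each $\beta_i$ $O(1/(\eta^as))$-Lipschitz, with at most $2^{n-1}$ of them nonzero at any point.
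\end{itemize}

Divide $[-\eta,\eta]$ into consecutive intervals $I_0,\ldots,I_{2J}$ of length $ms$. Define maps $f_t:\RR^{n-1}\to\RR^{n-1}$ as follows. On $I_{2i-1}$ let $f_t=u\circ v_i$. On $I_{2i}$, for $1\leq i<J$, let $f_t$ be $u$ composed with the linear interpolation from $v_i$ to $v_{i+1}$. On $I_0$ and $I_{2J}$, interpolate linearly so that $f_{\pm\eta}=\id$. Each $f_t$ is $(1+O(\eta))$-Lipschitz and moves points by $O(\eta ms)$, and $f_t(x)$ is $O(\eta)$-Lipschitz in $t$.

Let $\chi_i(t)$ rise linearly from $-1$ to $1$ on $I_{2i-1}$ and be constant before and after. The function
\[\phi(y,t)=\tau\sum_i\chi_i(t)\beta_i(y)\]
is $O(\eta)$-Lipschitz and takes values in $[-\tau,\tau]$. It equals $-\tau$ for $t\in I_0$ and $\tau$ for $t\in I_{2J}$. For $|t|\leq\eta$ set
\[h(x,t)=\bigl(f_t(x),\phi(f_t(x),t)\bigr).\]
Then $h(x,\pm\eta)=(x,\pm\tau)$. On $\RR^{n-1}\times[\eta,1-\eta]$, let $h$ fix $x$ and map the interval affinely onto $[\tau,1-\tau]$. Extend $h$ so that it commutes with integer translations in $t$. The resulting map is $(1+O(\eta))$-Lipschitz and moves points by $O(\eta)$.

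We claim that $h$ is locally $O(\eta)$-Lipschitz wherever its last coordinate is within less than $\tau$ of an integer. We may assume that $|t|<\eta$ and $|\phi(y,t)|<\tau$, where $y=f_t(x)$. Only the derivative of $f_t$ in $x$ needs to be checked. Note that $t\notin I_0\cup I_{2J}$, so $f_t$ is $u$ composed with a $(1+O(\eta))$-Lipschitz map. If $y\in N$, then $u$ contracts by $\eta$ at the relevant point, and we are done. Otherwise $y$ lies in a cube of some class $i$, and $\phi(y,t)=\tau\chi_i(t)$. So $t$ is interior to $I_{2i-1}$ and $y=u(v_i(x))$. Then $v_i(x)$ is within $\eta s$ of that cube, and $v_i$ contracts by $\eta$ near $x$. This proves the claim.

\subsection{All the hyperplanes}
Put $\eta_1=\eta$ and $\eta_{i+1}=\eta_i^{b+1}$. Let $h_i$ be the map just built, for the $i$th coordinate and with parameter $\eta_i$. The composition $g=h_n\circ\cdots\circ h_1$ is $(1+O(\eta))$-Lipschitz and moves points by $O(\eta)$.

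Suppose that the $i$th coordinate of $g(p)$ is within $\eta_n^b/2$ of an integer. The maps after $h_i$ move points by a total of $O(\eta_i^{b+1})$. So for small $\eta$, the $i$th coordinate of $h_i\circ\cdots\circ h_1(p)$ is within less than $\eta_i^b$ of that integer. By the claim, $g$ is locally $O(\eta)$-Lipschitz at $p$. Since $\eta_n^b/2$ is bounded below by a fixed power of $\eta$, the lemma follows. \qed

\end{document}
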